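\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\title{Essential dimension of $p$-primary Brauer classes in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Result}
\newtheorem*{maincor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\H}{\mathrm{H}}
\newcommand{\ed}{\mathrm{ed}}
\newcommand{\br}{\mathrm{Br}}
\newcommand{\alg}{\mathrm{Alg}}
\newcommand{\sle}{\mathrm{sl}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cl}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Over a field of characteristic $p$, every Brauer class of $p$-power order and every cyclic algebra of $p$-power degree is shown to be definable with two parameters. Earlier bounds either grew with the degree or required an extension of degree prime to $p$. More generally, for $n\geq1$ every nonzero class in the Milne-Kato group $\H^{n+1}_{p^\infty}$ has essential dimension exactly $n+1$ over an algebraically closed base field. These results come from a theorem about arbitrary commutative rings of characteristic $p$. In degree two it says that one sequence of Azumaya algebras on the affine plane specializes to every $p$-primary Brauer class of every such ring. The main new step stores a Witt vector of any length in the constant term of a single Teichm\"uller vector.
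\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let $k$ be a field and let $\mathcal F$ be a functor from field extensions of $k$ to sets. The essential dimension $\ed_k(\alpha)$ of $\alpha\in\mathcal F(K)$ is the least transcendence degree over $k$ of a subfield of $K$ to which $\alpha$ descends. Its supremum over all $K$ and $\alpha$ is $\ed_k(\mathcal F)$. If $K$ may first be replaced by an extension of degree prime to $p$, one obtains the essential $p$-dimension $\ed_k(\alpha;p)$. This paper is about $\ed_k$ itself, for Brauer classes and higher symbols in the bad characteristic.

Assume $\mathrm{char}(k)=p>0$. We will use the functors
\begin{eqnarray*}
\alg_{d}(K)&=&\{\textrm{isomorphism classes of central simple $K$-algebras of degree $d$}\}\\
\alg_{d,e}(K)&=&\{\textrm{elements of $\alg_d(K)$ of exponent dividing $e$}\}\\
{}_{p^m}\br(K)&=&\{\textrm{Brauer classes killed by $p^m$}\}\\
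{}_{p^\infty}\br(K)&=&\{\textrm{Brauer classes of $p$-power order}\}
\end{eqnarray*}
and the Milne-Kato groups $\H^{n+1}_{p^m}(K)$, whose union over $m$ is $\H^{n+1}_{p^\infty}(K)$. The group $\H^{n+1}_{p^m}(K)$ is generated by symbols $[w,b_1,\ldots,b_n)_{p^m}$, where $w\in W_m(K)$ is a Witt vector and the \emph{slots} $b_i$ lie in $K^\times$. For $n=1$ it is ${}_{p^m}\br(K)$, and $[w,b)_{p^m}$ is a cyclic algebra of degree $p^m$. We write $[z]=(z,0,0,\ldots)$ for the Teichm\"uller vector of $z$.

For $k$ algebraically closed, McKinnie \cite{McK} proved that the generic sum of $\ell$ symbols has essential dimension at least $\ell+n$ in $\H^{n+1}_p$. She deduced that $D_\ell=\bigotimes_{i=1}^\ell[x_i,y_i)_p$, over $k(x_1,y_1,\ldots,x_\ell,y_\ell)$, has essential dimension $\ell+1$ in ${}_p\br$. For higher exponents the following is known.
\begin{itemize}
\item[-] A sum of $\ell$ symbols in $\H^{n+1}_{p^m}$ has essential dimension at most $\ell n+m$ if $|k|\geq p^\ell$ (Chapman and McKinnie \cite[\S6]{CM}). For a cyclic algebra of degree $p^m$ the bound is $m+1$; see also \cite[\S5]{CMs}. The term $m$ is Ledet's upper bound for $\ed_k(\Z/p^m)$, which he conjectured to be sharp \cite{Le}.
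\item[-] The essential $p$-dimension of ${}_{p^\infty}\br$ is $2$; see Ofek and Reichstein \cite{OR} and the introduction of \cite{CMs}. This combines Albert's theorem that $p$-algebras are Brauer equivalent to cyclic algebras with the equality $\ed_k(\Z/p^m;p)=1$ of Reichstein and Vistoli \cite{RV}. The argument needs the prime to $p$ extension, since $\ed_k(\Z/p^2)=2$ \cite{Le}.
\item[-] Algebras, as opposed to their classes, need many parameters. Baek \cite{Ba} proved that $\ed_k(\alg_{p^r};p)=p^{2r-2}+1$ for $r\geq2$.
\end{itemize}

These results give no uniform bound on the essential dimension of $p$-primary Brauer classes. We determine it for every class, in every cohomological degree greater than one. The argument never divides by an element of the field, so it applies to any commutative $\Fp$-algebra $R$. In \S\ref{s3} we recall the groups $\H^{n+1}_{p^m}(R)$, in which a de Rham--Witt $n$-form $\eta$ has a class $\cl{\eta}_m$.

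\begin{main}[Theorem \ref{tmain}]
Let $R$ be a commutative $\Fp$-algebra and let $n\geq1$. Every element of $\H^{n+1}_{p^\infty}(R)$ has the form
\[\cl{[z]\,d[b_1]\cdots d[b_n]}_m\]
for some $m\geq1$ and $z,b_1,\ldots,b_n\in R$. Any finite set of elements is pulled back along a single homomorphism from a polynomial ring over $\Fp$ in $n+1$ variables.
\end{main}

\noindent For $n=1$ this extends Albert's theorem from fields to rings, and it makes the cyclic algebra come from the affine plane.

\begin{maincor}[Corollary \ref{cring}]
There are Azumaya algebras $\mathcal A_1,\mathcal A_2,\ldots$ over $\Fp[X,Y]$, with $\mathcal A_m$ of degree $p^m$, such that every $p$-primary Brauer class over every commutative $\Fp$-algebra is represented by a specialization of some $\mathcal A_m$.
\end{maincor}

\begin{maincor}[Corollaries \ref{ced} and \ref{ccyc}]
Let $k$ be any field of characteristic $p$ and let $n\geq1$. Then
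\[\ed_k({}_{p^\infty}\br)=2\qquad\textrm{and}\qquad\ed_k(\H^{n+1}_{p^\infty})=n+1.\]
If $k$ is algebraically closed, every nonzero class attains these values. Moreover, every cyclic algebra of degree $p^m$ is isomorphic to one of the form $[[z],b)_{p^m}$, and so has essential dimension at most $2$ in $\alg_{p^m}$.
\end{maincor}

In particular $D_\ell$ has essential dimension $2$ in $\alg_{p^\ell}$, although it has essential dimension $\ell+1$ in $\alg_{p^\ell,p}$. Corollary \ref{cfixed} interpolates between these two values. It also shows that in ${}_{p^m}\br$ essential dimension and symbol length agree up to a factor of two, whatever $m$ is.

\begin{remark}
The hypothesis $n\geq1$ cannot be dropped, because $\ed_k(\Z/p^2)=2$. We prove nothing about Ledet's conjecture. We also do not find the exact essential dimension of a sum of several symbols when the exponent of the descended class is prescribed. For Brauer classes we obtain it up to the factor of two just mentioned.
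\end{remark}

\section{Cyclic algebras of degree 4, methods and outline}\label{s2}

The smallest new case can be checked by hand and shows the mechanism. Symbols over a field are additive in $w$ and multiplicative in each slot. They do not change when the Frobenius $F$ is applied to $w$, and $[V^i[x],x)_{p^m}=0$, where $V$ is the shift on Witt vectors.

\begin{proposition}\label{pfour}
Let $K$ be a field of characteristic $2$, let $a_0,a_1\in K$ and let $b\in K^\times$. Then
\[[(a_0,a_1),b)_4\cong[(z,0),b)_4,\qquad\textrm{where }z=b^{-1}+a_0^4+a_1^4b.\]
\end{proposition}

\begin{proof}
The addition law of $W_2(K)$ gives
\[[z]=(a_0^4,a_1^4)+[b^{-1}]+[a_1^4b]+V[a_0^4b^{-1}]+V[a_0^4a_1^4b].\]
Each of the last four terms is $V^i[x]$ with $x=g^4b^{\pm1}$. If $g\neq0$, then
\[0=[V^i[x],x)_4=4\,[V^i[x],g)_4\pm[V^i[x],b)_4=\pm[V^i[x],b)_4.\]
So these terms contribute nothing, and the first term contributes $[(a_0,a_1),b)_4$. The two algebras have the same class and the same degree.
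\end{proof}

The generic cyclic extension of degree $4$ needs two parameters by itself. Proposition \ref{pfour} does not descend that extension. It replaces it with another maximal subfield, which differs from it by terms that the slot $b$ kills.

\medskip
{\bf Methods and outline.} In \S\ref{s3} we collect the rules for computing with de Rham--Witt forms. In \S\ref{s4} we generalize Proposition \ref{pfour}. We write down a Laurent polynomial whose Teichm\"uller vector has a prescribed constant term. Once its coefficients are raised to a large $p$-power, every other term is killed by the slot. The constant term is computed on ghost components, as in the Schmid--Witt residue formula \cite{Wi}. Its use to remove parameters is the new ingredient of this paper.

In \S\ref{s5} we show that finitely many classes can be given common slots if the exponent is allowed to grow. Over a field and for $n=1$ this is due to Albert \cite[Ch.~VII]{Al}. Explicit versions, and related statements in higher degree, are given by Chapman, Florence and McKinnie \cite{CFM} and by Chapman \cite{Ch}. The idea of translating a slot by a $p$-power comes from that circle of arguments; we need a form of it that is valid over rings. Brauer groups of rings of characteristic $p$ were studied, in terms of generators, by Knus, Ojanguren and Saltman \cite{KOS}. The main theorem and its corollaries are proved in \S\ref{s6}.

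\section{De Rham--Witt forms and Milne-Kato cohomology}\label{s3}

Throughout, $R$ is a commutative $\Fp$-algebra. Let $W_m\Omega^\bullet_R$ be its de Rham--Witt complex of level $m$ \cite[I.1, I.2]{Il}. The restriction maps $r:W_{m+1}\Omega^\bullet_R\to W_m\Omega^\bullet_R$ are surjective, and we write $W\Omega^\bullet_R$ for the inverse limit. It is a strictly graded-commutative differential graded algebra with $W\Omega^0_R=W(R)$. It carries a ring endomorphism $F$ and an additive endomorphism $V$ satisfying
\begin{equation}\label{erules}
FV=VF=p,\qquad FdV=d,\qquad V(x)y=V(xFy),\qquad Fd[a]=[a]^{p-1}d[a].
\end{equation}
On $W(R)$ the map $F$ raises each component to the $p$-th power. The group $W_m\Omega^j_R$ is killed by $p^m$, and it is generated by the forms
\begin{equation}\label{egens}
V^{i_0}[x]\;dV^{i_1}[u_1]\cdots dV^{i_j}[u_j],\qquad x,u_1,\ldots,u_j\in R,\quad 0\leq i_0,\ldots,i_j<m.
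\end{equation}

Set
\[\H^{n+1}_{p^m}(R)=\mathrm{coker}\left(F-r:W_{m+1}\Omega^n_R\longrightarrow W_m\Omega^n_R\right).\]
Since $V$ commutes with $F$ and $r$, it induces maps $\H^{n+1}_{p^m}(R)\to\H^{n+1}_{p^{m+1}}(R)$. We denote their direct limit by $\H^{n+1}_{p^\infty}(R)$. For $\eta\in W\Omega^n_R$, let $\cl{\eta}_m$ be the image in $\H^{n+1}_{p^\infty}(R)$ of the class of $\eta$ in $\H^{n+1}_{p^m}(R)$, and put $\cl{\eta}_0=0$. The element $\cl{\eta}_m$ is killed by $p^m$ and depends only on the image of $\eta$ in $W_m\Omega^n_R$. We will use two standard comparisons.

\medskip
\noindent{\it Fields.} If $K$ is a field, then $\H^{n+1}_{p^m}(K)$ is the Milne-Kato group of \S\ref{s1}, the transition maps are injective with cokernel $\H^{n+1}_p(K)$, and
\begin{equation}\label{esymbol}
[w,b_1,\ldots,b_n)_{p^m}=\cl{w\,[b_1\cdots b_n]^{-1}d[b_1]\cdots d[b_n]}_m.
\end{equation}
See \cite{Ka} and \cite[Theorems 2.27 and 2.31]{AJO}.

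\medskip
\noindent{\it Smooth algebras.} If $S$ is smooth over $\Fp$, there is a natural surjection
\begin{equation}\label{ebr}
\H^2_{p^\infty}(S)\longrightarrow{}_{p^\infty}\br(S).
\end{equation}
Indeed, on the \'etale site of $\mathrm{Spec}(S)$ there is an exact sequence
\[0\longrightarrow\mathbb G_m/\mathbb G_m^{p^m}\longrightarrow W_m\Omega^1\stackrel{F-1}{\longrightarrow}W_m\Omega^1/dV^{m-1}\mathcal O\longrightarrow0\]
(\cite[I.5.7]{Il}, \cite[\S1]{CTSS}). The sheaves $W_m\Omega^1$ and $dV^{m-1}\mathcal O$ have no higher cohomology on an affine scheme. Hence $\H^2_{p^m}(S)=\H^1_{\textrm{\'et}}(S,\mathbb G_m/\mathbb G_m^{p^m})$, and this group maps onto ${}_{p^m}\br(S)$ compatibly with the transition maps. We choose the sign in (\ref{ebr}) so that, over the function field, (\ref{esymbol}) is sent to the class of the cyclic algebra.

\medskip
Call $\theta=d[b_1]\cdots d[b_j]$ a \emph{basic form}, with \emph{product} $B=b_1\cdots b_j$. We allow $j=0$, in which case $\theta=B=1$.

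\begin{lemma}\label{lrules}
Let $\eta\in W\Omega^n_R$, $\xi\in W\Omega^{n-1}_R$ and $m\geq1$.
\begin{enumerate}
\item $\cl{F\eta}_m=\cl{\eta}_m$, and $\cl{V\eta}_m=\cl{p\eta}_m=\cl{\eta}_{m-1}$.
\item $\cl{d\xi}_m=0$.
\item Let $\theta=d[b_1]\cdots d[b_j]$ have product $B$. Then $F^i\theta=[B]^{p^i-1}\theta$, and $[\mu]\theta$ is closed for every monomial $\mu$ in $b_1,\ldots,b_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the definitions and $FV=p$. By (1) and $FdV=d$ we have $\cl{d\xi}_m=\cl{dV\xi}_m=\cdots=\cl{dV^m\xi}_m$. The form $dV^m\xi$ vanishes at level $m$, which gives (2). The first claim of (3) follows from (\ref{erules}). The second holds because $d[\mu]$ is a $W(R)$-linear combination of the $d[b_i]$, and $d[b_i]\,\theta=0$.
\end{proof}

We also need the familiar expansion of a Witt vector into monomials.

\begin{lemma}\label{lexp}
Let $A_0$ be a commutative ring and let $A$ be $A_0[t]$ or $A_0[t,t^{-1}]$. Every $w\in W_m(A)$ is a finite sum
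\[w=\sum_{i=0}^{m-1}\sum_eV^i[\gamma_{i,e}\,t^e],\qquad\gamma_{i,e}\in A_0.\]
\end{lemma}

\begin{proof}
Let $\sum_e\gamma_{0,e}t^e$ be the first component of $w$. Then $w-\sum_e[\gamma_{0,e}t^e]$ lies in $VW_{m-1}(A)$, and we use induction on $m$.
\end{proof}

\section{Constant terms of Teichm\"uller vectors}\label{s4}

In this section $n\geq1$. We fix $b=b_1,b_2,\ldots,b_n\in R$ and set $\theta=d[b_1]\cdots d[b_n]$. The first lemma describes the terms that the slot $b$ kills. Let $v_p$ denote the $p$-adic valuation on $\Z$.

\begin{lemma}\label{lkill}
Let $g\in R$, let $\mu$ be a monomial in $b_2,\ldots,b_n$, and let $e\geq1$. If $q$ is a power of $p$ with $q\geq p^{m+v_p(e)}$, then $\cl{[g^q\mu\,b^{e-1}]\,\theta}_m=0$.
\end{lemma}

\begin{proof}
Put $\eta=[g^q\mu\,b^{e-1}]\theta$ and $\theta'=d[b_2]\cdots d[b_n]$. The form $[\mu]\theta'$ is closed, so
\[d\left([g^qb^e]\,[\mu]\theta'\right)=e\,\eta+q\,[g^{q-1}b^e\mu]\,d[g]\,\theta'.\]
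Write $e=p^ve'$ with $p\nmid e'$. Since $p^{m+v}$ divides $q$, Lemma \ref{lrules} gives $e'\cl{\eta}_m=\cl{e\eta}_{m+v}=0$. As $\cl{\eta}_m$ has $p$-power order, it is zero.
\end{proof}

Fix $\ell,m\geq1$. Let $A_0=\Z[c_{s,j}]$ be the polynomial ring in variables $c_{s,j}$ with $1\leq s\leq\ell$ and $0\leq j<m$. Define
\[f_s=t^{-1}+\sum_{j=0}^{m-1}c_{s,j}\,t^{p^j-1},\qquad N_s=p^{m(s+2)},\qquad f=\sum_{s=1}^\ell t^{N_s}f_s\in A_0[t].\]
Use Lemma \ref{lexp} to write
\begin{equation}\label{eexp}
[t^{-N_s}f]=\sum_{i=0}^{m-1}\sum_{e\in\Z}V^i[\gamma^s_{i,e}\,t^e]\qquad\textrm{in }W_m(A_0[t,t^{-1}]).
\end{equation}

\begin{lemma}\label{lconst}
For all $s$ and $i$, the difference $\gamma^s_{i,0}-c_{s,i}$ lies in $\Z[c_{s,0},\ldots,c_{s,i-1}]$.
\end{lemma}

\begin{proof}
Let $\mathrm{CT}$ denote the coefficient of $t^0$. Take the $i$-th ghost component of (\ref{eexp}) and apply $\mathrm{CT}$. This gives
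\begin{equation}\label{eghost}
\mathrm{CT}\left((t^{-N_s}f)^{p^i}\right)=\sum_{h=0}^ip^h(\gamma^s_{h,0})^{p^{i-h}}.
\end{equation}

A term in the expansion of $f^{p^i}$ is a product of $p^i$ monomials, taken from summands of $f$ with indices $s_1,\ldots,s_{p^i}$. Its degree in $t$ is $N_{s_1}+\cdots+N_{s_{p^i}}+\epsilon$ with $|\epsilon|<p^{2m}$. Suppose this degree is $p^iN_s$. Each of $N_1,\ldots,N_\ell$ is divisible by $p^{2m}$, so $\epsilon=0$. Since $p^i<p^m$, uniqueness of expansions in base $p^m$ then forces $s_1=\cdots=s_{p^i}=s$.

The left side of (\ref{eghost}) is therefore $\mathrm{CT}(f_s^{p^i})$. This is the coefficient of $t^{p^i}$ in
\[\Big(1+\sum_jc_{s,j}\,t^{p^j}\Big)^{p^i},\]
which is $p^ic_{s,i}$ plus a polynomial in $c_{s,0},\ldots,c_{s,i-1}$. By induction on $i$, (\ref{eghost}) shows that $p^i(\gamma^s_{i,0}-c_{s,i})$ is a polynomial in $c_{s,0},\ldots,c_{s,i-1}$. Since $\gamma^s_{i,0}\in A_0$, the lemma follows.
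\end{proof}

\begin{proposition}\label{pteich}
Let $w_1,\ldots,w_\ell\in W(R)$ and $m\geq1$. There are $z\in R$ and integers $e_1,\ldots,e_\ell\geq0$, with $e_\ell=0$, such that
\[\cl{w_s\,\theta}_m=\cl{[z\,b^{e_s}]\,\theta}_m\qquad\textrm{for }1\leq s\leq\ell.\]
\end{proposition}

\begin{proof}
By Lemma \ref{lconst} we can choose $a=(a_{s,j})$ in $R$, one entry at a time, so that
\[\left(\gamma^s_{0,0}(a),\ldots,\gamma^s_{m-1,0}(a)\right)\]
is the image of $w_s$ in $W_m(R)$ for every $s$. Choose $q=p^N>N_\ell$ with $q\geq p^m|e|$ for each of the finitely many exponents $e$ occurring in (\ref{eexp}). Multiplying (\ref{eexp}) by $[t^{q-1}]$ gives
\[[t^{q-1-N_s}f]=\sum_{i,e}V^i[\gamma^s_{i,e}\,t^{e+(q-1)p^i}].\]
No negative power of $t$ occurs here, so the identity holds in the subring $W_m(A_0[t])$.

Substitute $c_{s,j}\mapsto a_{s,j}^q$ and $t\mapsto b$. Since $R$ has characteristic $p$, the coefficient $\gamma^s_{i,e}$ is sent to $\gamma^s_{i,e}(a)^q$. Put
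\[C=b_2\cdots b_n,\qquad z=C^{q-1}\,b^{q-1-N_\ell}\,f(a^q,b),\qquad e_s=N_\ell-N_s.\]
After multiplying by $[C^{q-1}]$ we obtain, in $W_m(R)$,
\begin{equation}\label{espec}
[z\,b^{e_s}]=\sum_{i,e}V^i[x_{i,e}],\qquad x_{i,e}=\gamma^s_{i,e}(a)^q\,C^{(q-1)p^i}\,b^{e+(q-1)p^i}.
\end{equation}

The terms of (\ref{espec}) with $e=0$ add up to $F^N(w_s)\,[bC]^{q-1}$. Their contribution to $\cl{[zb^{e_s}]\theta}_m$ is
\[\cl{F^N(w_s)\,[bC]^{q-1}\theta}_m=\cl{F^N(w_s\theta)}_m=\cl{w_s\theta}_m.\]
A term with $e\neq0$ contributes
\[\cl{V^i([x_{i,e}]F^i\theta)}_m=p^i\cl{[x_{i,e}(bC)^{p^i-1}]\theta}_m=p^i\cl{[\gamma^s_{i,e}(a)^q\,C^{qp^i-1}\,b^{e+qp^i-1}]\theta}_m.\]
By the choice of $q$ we have $e+qp^i\geq1$, $v_p(e+qp^i)=v_p(e)$ and $q\geq p^{m+v_p(e)}$. This contribution is therefore zero by Lemma \ref{lkill}.
\end{proof}

\section{Common slots}\label{s5}

Fix $n\geq1$. For a basic form $\theta$ of degree $j\leq n$, define the subgroup
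\[S_m(\theta)=\left\{\cl{\xi\,\theta}_m\;\middle|\;\xi\in W\Omega^{n-j}_R\right\}\subset\H^{n+1}_{p^\infty}(R).\]
By Lemma \ref{lrules}(1) we have $0=S_0(\theta)\subset S_1(\theta)\subset\cdots$. The union of the groups $S_m(1)$ is all of $\H^{n+1}_{p^\infty}(R)$. For the rest of this section $\theta$ is a basic form of degree $j<n$, and our goal is to add one slot to it.

\begin{lemma}\label{lgen}
The group $S_m(\theta)$ is generated by the classes $\cl{[x]\,d[u_1]\cdots d[u_{n-j}]\,\theta}_m$ with $x,u_i\in R$.
\end{lemma}

\begin{proof}
It suffices to consider $\cl{\xi\theta}_m=\cl{F^m(\xi\theta)}_m$ with $\xi$ of the form (\ref{egens}). For $i<m$ we have
\[F^mV^i[x]=p^i[x]^{p^{m-i}}\qquad\textrm{and}\qquad F^mdV^i[u]=[u]^{p^{m-i}-1}d[u].\]
Also $F^m\theta$ is a Teichm\"uller vector times $\theta$. So $\cl{\xi\theta}_m$ is an integer multiple of a class of the stated form.
\end{proof}

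\begin{lemma}\label{lmove}
Let $b,s\in R$, let $q=p^M$ and put $b'=b+s^q$. Then $S_M(d[b]\,\theta)\subset S_M(d[b']\,\theta)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lexp} to $[t-c]\in W_M(\Fp[c][t])$ and substitute $c\mapsto s^q$, $t\mapsto b'$. This expresses $[b]\in W_M(R)$ as a sum of terms $V^i[g^qb'^e]$ with $g\in R$ and $e\geq0$. For any $\xi\in W\Omega^{n-j-1}_R$, applying $F^i$ gives
\[\cl{\xi\;dV^i[g^qb'^e]\;\theta}_M=\cl{F^i(\xi)\;d[g^qb'^e]\;F^i\theta}_M.\]
The form $F^i\theta$ is a $W(R)$-multiple of $\theta$. The form $d[g^q]$ is divisible by $p^M$, so at level $M$ the form $d[g^qb'^e]$ is a $W(R)$-multiple of $d[b']$. The displayed class therefore lies in $S_M(d[b']\theta)$.
\end{proof}

The element $s$ in Lemma \ref{lmove} is arbitrary. We use this freedom to absorb one more class, up to an error of lower level.

\begin{lemma}\label{labsorb}
Let $m,M\geq1$ and $b\in R$, and let $\alpha=\cl{[x]\,d[u_1]\cdots d[u_{n-j}]\,\theta}_m$. There is $b'\in R$ such that
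\[S_M(d[b]\,\theta)\subset S_{M+m}(d[b']\,\theta)\qquad\textrm{and}\qquad\alpha\in S_{M+m}(d[b']\,\theta)+S_{m-1}(\theta).\]
\end{lemma}

\begin{proof}
Write $u=u_1$. Let $\tau=d[u_2]\cdots d[u_{n-j}]\,\theta$ have product $T$, and let $\sigma=d[u]\,\tau$, with product $U=uT$. Set
\[q=p^M,\qquad s=x-b\,U^{q-1},\qquad b'=b+s^q,\qquad\beta=\cl{[b']\,F^M\sigma}_m.\]
The first inclusion follows from Lemma \ref{lmove}. We show that $\beta\in S_{M+m}(d[b']\theta)$ and that $\beta-\alpha\in S_{m-1}(\theta)$.

We have $qF^M\sigma=d[u^q]\,[T]^{q-1}\tau$, and $[T]^{q-1}\tau$ is closed. Hence
\[d\left([b'u^q]\,[T]^{q-1}\tau\right)=q\,[b']F^M\sigma+[u^qT^{q-1}]\,d[b']\,\tau.\]
By Lemma \ref{lrules},
\[\beta=\cl{q\,[b']F^M\sigma}_{M+m}=-\cl{[u^qT^{q-1}]\,d[b']\,\tau}_{M+m}\in S_{M+m}(d[b']\,\theta).\]

Next, $[b']\equiv[b]+[s^q]$ modulo the ideal $VW(R)$, and
\[\cl{[s^q]F^M\sigma}_m=\cl{F^M([s]\sigma)}_m=\cl{[s]\sigma}_m.\]
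Since $F^M\sigma=[U]^{q-1}\sigma$, it follows that $\beta=\cl{w\sigma}_m$ for some $w\in W(R)$ with
\[w\equiv[bU^{q-1}]+[s]\equiv[x]\pmod{VW(R)}.\]
Write $w=[x]+Vy$. Then $\beta-\alpha=\cl{V(y\,F\sigma)}_m=\cl{y\,F\sigma}_{m-1}$, which lies in $S_{m-1}(\theta)$.
\end{proof}

\begin{proposition}\label{pslot}
Let $\Sigma$ be a finite subset of $S_m(\theta)$. There are $b\in R$ and $M\geq1$ with $\Sigma\subset S_M(d[b]\,\theta)$.
\end{proposition}

\begin{proof}
We prove a stronger statement by induction on $m$: for every $b_0\in R$ and $M_0\geq1$, there are $b$ and $M$ with
\[S_{M_0}(d[b_0]\,\theta)\cup\Sigma\subset S_M(d[b]\,\theta).\]
For $m=0$ take $b=b_0$ and $M=M_0$. Let $m\geq1$. By Lemma \ref{lgen} we may assume that $\Sigma=\{\alpha_1,\ldots,\alpha_h\}$ consists of classes as in Lemma \ref{labsorb}. Apply that lemma to $\alpha_1,\ldots,\alpha_h$ in turn, each time starting from the slot and level produced by the previous step. We obtain $b_1$, $M_1$ and $\epsilon_1,\ldots,\epsilon_h\in S_{m-1}(\theta)$ such that $S_{M_1}(d[b_1]\theta)$ contains $S_{M_0}(d[b_0]\theta)$ and all of the $\alpha_i-\epsilon_i$. Now apply the induction hypothesis to $b_1$, $M_1$ and $\{\epsilon_1,\ldots,\epsilon_h\}$.
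\end{proof}

\section{Essential dimension of $p$-primary classes}\label{s6}

\begin{theorem}\label{tmain}
Let $R$ be a commutative $\Fp$-algebra, let $n\geq1$, and let $\alpha_1,\ldots,\alpha_\ell\in\H^{n+1}_{p^\infty}(R)$. There are $m\geq1$, elements $z,b_1,\ldots,b_n\in R$ and integers $e_1,\ldots,e_\ell\geq0$, with $e_\ell=0$, such that
\[\alpha_s=\cl{[z\,b_1^{e_s}]\;d[b_1]\cdots d[b_n]}_m\qquad\textrm{for }1\leq s\leq\ell.\]
\end{theorem}

\begin{proof}
The classes $\alpha_s$ lie in $S_{m_0}(1)$ for some $m_0$. Applying Proposition \ref{pslot} $n$ times, we find $b_n,\ldots,b_1$ and $m$ such that they all lie in $S_m(\theta)$, where $\theta=d[b_1]\cdots d[b_n]$. Since $\theta$ has degree $n$, this means that $\alpha_s=\cl{w_s\theta}_m$ with $w_s\in W(R)$. Proposition \ref{pteich} finishes the proof.
\end{proof}

We first apply the theorem to Brauer groups of rings. Let $P=\Fp[X,Y]$, and let $\beta_m\in\br(P)$ be the image of $\cl{[X]\,d[Y]}_m$ under (\ref{ebr}). Over $\Fp(X,Y)$ it is the class of the cyclic algebra $[[XY],Y)_{p^m}$. Since $P$ is regular of dimension two, $\beta_m$ is represented by an Azumaya $P$-algebra $\mathcal A_m$ with this generic fibre \cite{AG}. In particular $\mathcal A_m$ has degree $p^m$.

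We will use the fact that $\br(A)\to\br(A/I)$ is an isomorphism for every henselian pair $(A,I)$ (\cite{St}; see also \cite[\S2.1]{BC}).

\begin{corollary}\label{cring}
Let $R$ be a commutative $\Fp$-algebra.
\begin{enumerate}
\item Every finite subgroup of ${}_{p^\infty}\br(R)$ lies in the image of ${}_{p^\infty}\br(P)$ under a single homomorphism $P\to R$.
\item Every $\alpha\in{}_{p^\infty}\br(R)$ is the class of $\mathcal A_m\otimes_PR$, for some $m$ and some homomorphism $P\to R$.
\item Every such $\alpha$ is split by a Galois $\Z/p^m$-algebra over $R$ and by $R[x]/(x^{p^m}-b)$, for some $m$ and some $b\in R$.
\end{enumerate}
\end{corollary}

\begin{proof}
The Brauer group commutes with filtered direct limits of rings. So we may assume $R=A/I$, where $A$ is a polynomial ring over $\Fp$ in finitely many variables. The given classes lift to $p$-primary classes over the henselization of $A$ along $I$. They therefore come from ${}_{p^\infty}\br(S)$ for an \'etale $A$-algebra $S$ with a map $S\to R$. As $S$ is smooth over $\Fp$, parts (1) and (2) follow from the surjection (\ref{ebr}) and Theorem \ref{tmain} applied to $S$.

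By (2) it is enough to prove (3) for $\beta_m$. The Artin--Schreier--Witt cover of $P$ defined by $[XY]$ and the ring $P[x]/(x^{p^m}-Y)$ are both regular, and both split $\beta_m$ generically. The Brauer group of a regular domain embeds in that of its fraction field \cite{AG}, so both split $\beta_m$.
\end{proof}

From now on $k$ is a field of characteristic $p$ and $K$ is an extension of $k$.

\begin{corollary}\label{ced}
Let $n\geq1$.
\begin{enumerate}
\item Any finite set of classes in $\H^{n+1}_{p^\infty}(K)$ descends to a subfield $k(z,b_1,\ldots,b_n)$ of $K$.
\item If $k$ is algebraically closed, then $\ed_k(\alpha)=n+1$ for every nonzero $\alpha\in\H^{n+1}_{p^\infty}(K)$.
\item For every $k$ we have $\ed_k(\H^{n+1}_{p^\infty})=n+1$. In particular $\ed_k({}_{p^\infty}\br)=2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is Theorem \ref{tmain}. Suppose $k$ is algebraically closed and $E/k$ has transcendence degree at most $n$. Then $E$ is a $C_n$ field, so $\H^{n+1}_p(E)=0$ \cite{KK}. By induction on $m$ we get $\H^{n+1}_{p^m}(E)=0$ for all $m$, which proves (2). The generic symbol is a nonzero class \cite[\S5]{McK}. Since the essential dimension of a functor does not increase when $k$ is replaced by its algebraic closure, (3) follows from (1) and (2).
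\end{proof}

A single symbol already has its slots, so \S\ref{s5} is not needed for it and the exponent does not grow.

\begin{corollary}\label{ccyc}
Let $m,n\geq1$.
\begin{enumerate}
\item For $w\in W_m(K)$ and $b_1,\ldots,b_n\in K^\times$ there is $z\in K$ with
\[[w,b_1,\ldots,b_n)_{p^m}=[[z],b_1,\ldots,b_n)_{p^m}.\]
So a symbol has essential dimension at most $n+1$ in $\H^{n+1}_{p^m}$.
\item Every cyclic $K$-algebra of degree $p^m$ is isomorphic to some $[[z],b)_{p^m}$. Any finite sequence of cyclic algebras $[w_s,b)_{p^m}$ with a common slot $b$ descends to a subfield $k(z,b)$.
\item If $A$ is a central simple $K$-algebra of $p$-power degree, then for all large $i$ the matrix algebra $M_{p^i}(A)$ descends to a subfield $k(z,b)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from (\ref{esymbol}), Proposition \ref{pteich} and the injectivity of $\H^{n+1}_{p^m}(K)\to\H^{n+1}_{p^\infty}(K)$. Part (2) follows in the same way, because Brauer equivalent algebras of equal degree are isomorphic. By Theorem \ref{tmain}, the class of $A$ in (3) is represented by a cyclic algebra of degree $p^m$ for every large $m$. That algebra is a matrix algebra over $A$ once $p^m\geq\deg A$, and (2) applies.
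\end{proof}

We now prescribe the exponent of the descended class. For $\alpha\in{}_{p^m}\br(K)$, let $\sle(\alpha)$ be the least number of symbols $[w,b)_{p^m}$ with sum $\alpha$.

\begin{corollary}\label{cfixed}
Let $k$ be algebraically closed and let $m,\ell\geq1$.
\begin{enumerate}
\item In the functor ${}_{p^m}\br$ every class satisfies $\sle(\alpha)\leq\ed_k(\alpha)\leq2\,\sle(\alpha)$.
\item In each of the functors ${}_{p^m}\br$ and $\alg_{p^\ell,p^m}$ we have
\[\lceil\ell/m\rceil\leq\ed_k(D_\ell)\leq2\lceil\ell/m\rceil,\]
and $\ed_k(D_\ell)=2$ when $m\geq\ell$.
\end{enumerate}
\end{corollary}

\begin{proof}
The lower bound in (1) is due to Chapman and McKinnie \cite[\S5]{CM}. The upper bound comes from applying Corollary \ref{ccyc} to each symbol.

The algebra $D_\ell$ has index $p^\ell$, so its symbol length in ${}_{p^m}\br$ is at least $\ell/m$. With (1) this gives the lower bound in (2). A tensor product of cyclic $p$-algebras is cyclic (\cite[Ch.~VII]{Al}; see also \cite{CFM}). Hence $D_\ell$ is a tensor product of $\lceil\ell/m\rceil$ cyclic algebras of degree dividing $p^m$, and Corollary \ref{ccyc}(2) gives the upper bound. Finally, $\ed_k(D_\ell)\geq2$ by Corollary \ref{ced}(2).
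\end{proof}

Part (2) shows that the level $m$ in Theorem \ref{tmain} cannot be bounded in terms of the order of the classes, even when that order is $p$. We close with a consequence of Corollary \ref{cring} in characteristic zero.

\begin{corollary}
Let $\mathcal O$ be a henselian valuation ring with residue characteristic $p$ and fraction field $L$ of characteristic $0$. Every $p$-primary class in $\br(\mathcal O)$ descends, over $L$, to a subfield of transcendence degree at most $2$ over $\mathbb Q$.
\end{corollary}

\begin{proof}
Let $\alpha$ be such a class. By Corollary \ref{cring}, its reduction modulo $p$ is the image of some $\beta_m$ under a map $P\to\mathcal O/p\mathcal O$. Lift this to a map $\Z[X,Y]\to\mathcal O$. The pair $(\mathcal O,p\mathcal O)$ is henselian, so the lift extends to the henselization $P^h$ of $\Z[X,Y]$ along $(p)$. The class $\beta_m$ lifts to $\br(P^h)$. The image of this lift in $\br(\mathcal O)$ agrees with $\alpha$ modulo $p$, and hence equals $\alpha$. The image of $P^h$ in $L$ is algebraic over the subfield generated by the images of $X$ and $Y$.
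\end{proof}

\end{document}
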